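\documentclass{amsart}
\usepackage{amssymb, amsmath, mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathscr{E}}
\newcommand{\Rm}{\mathscr{R}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ho}{\widehat{\omega}}

\title[A polynomial bound for Einstein four-manifolds]{A polynomial bound for the topology of\\ Einstein four-manifolds in terms of volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are universal constants $C$ and $A$ such that every unit ball $B$ in a complete Einstein $4$-manifold, with Einstein constant in $[-3,3]$, satisfies
$$\int_B|\Rm|^2\,d\mu\le C\,{\rm Vol}(B)^{-A}.$$
Consequently, the Yamabe constant of a positive Einstein metric on a closed $4$-manifold $M$ is at most a universal multiple of $\chi(M)^{-1/(2A)}$. This gives a polynomial rate in the curvature estimate of Cheeger and Naber, and no rate slower than polynomial is possible. The main ingredient is a regularity theorem which assumes neither a lower volume bound nor an energy bound. On the four-sphere we also bound the curvature pointwise by a power of the Yamabe constant.
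\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be a complete Einstein $4$-manifold, so that ${\rm Ric}_g=\lambda g$ for a constant $\lambda$. We write $|\Omega|$ for the volume of $\Omega\subset M$, and define its {\it energy} by
$$
\E(\Omega):=\frac1{8\pi^2}\int_\Omega|\Rm|^2\,d\mu,\qquad |\Rm|^2=\tfrac14R_{ijk\ell}R^{ijk\ell}.
$$
For closed $M$, the Chern-Gauss-Bonnet formula reads $\E(M)=\chi(M)$. If $\lambda=3$, the Yamabe constant is $Y(M,[g])=12|M|^{1/2}$, by Obata's theorem \cite{Obata}.

Gap theorems restrict the Einstein metrics whose Yamabe constant is large. Gursky \cite{G} showed that an Einstein metric on $S^4$ is round once its Yamabe constant reaches $1/\sqrt3$ times the round value. Akutagawa, Endo and Seshadri \cite{AES} lowered this threshold by proving that Einstein metrics on $S^4$ cannot degenerate while their Yamabe constants stay bounded below by a positive number. On the other hand, positive Einstein metrics have recently been found on infinitely many $4$-manifolds \cite{Oz1}, \cite{BL}. So one would like to know how large the volume can be when the topology is complicated. A qualitative answer is the following.

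\begin{thm}[Cheeger-Naber \cite{CN}]\label{ThmCN}
For each $v>0$ there is $C(v)<\infty$ such that $\E(B(p,1))\le C(v)$ whenever $|\lambda|\le3$ and $|B(p,1)|\ge v$.
\end{thm}

The proof uses compactness arguments at a fixed value of $v$, as does its extension to higher dimensions \cite{JN}. To our knowledge, no rate for $C(v)$ as $v\to0$ has been established. Our main result is that the rate is polynomial.

\begin{thm}\label{Main1}
There are universal constants $C,A>0$ such that
$$
\E(B(p,1))\le C\,|B(p,1)|^{-A}
$$
for every complete Einstein $4$-manifold with $|\lambda|\le3$ and every point $p$.
\end{thm}

This yields a gap theorem on every closed $4$-manifold, together with bounds for the Ricci-flat spaces which arise as bubbles.

\begin{thm}\label{Main2}
With the same $A$ and a universal $C$, the following hold.\\
$(1)$ Every positive Einstein metric $g$ on a closed $4$-manifold $M$ satisfies
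$$Y(M,[g])\le C\,\chi(M)^{-1/(2A)}.$$
$(2)$ Every Ricci-flat ALE $4$-space $X$ with end $S^3/\Gamma$ satisfies $\chi(X)\le C\,|\Gamma|^A$.\\
$(3)$ Every complete Ricci-flat $4$-manifold satisfies $\E(B(p,r))\le C\,(r^4/|B(p,r)|)^A$ for all $r>0$. In particular, its energy grows at most polynomially.
\end{thm}

On the four-sphere, we obtain a quantitative form of the compactness theorem of \cite{AES}.

\begin{thm}\label{Main3}
There are universal constants $C,A'>0$ such that every Einstein metric on $S^4$ with $|\lambda|\le3$ satisfies $|\Rm|(x)\le C\,|B(x,1)|^{-A'}$ at every point $x$. If $\lambda=3$, then
$$\max|\Rm|\le C\,Y(S^4,[g])^{-2A'}.$$
\end{thm}

Theorem \ref{Main1} rests on a regularity result that is valid under arbitrary collapse. Let $V_{-1}(r)$ be the volume of an $r$-ball in hyperbolic $4$-space, and set
$$
\theta(x,r):=\log\frac{V_{-1}(r)}{|B(x,r)|}.
$$
For $|\lambda|\le 3$, this function is nonnegative and nondecreasing in $r$, by the Bishop-Gromov theorem. We say that $x$ is {\it $\eta$-split at scale $r$} if it lies within $\eta r$ of the midpoint of a minimizing geodesic of length $2r/\eta$.

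\begin{prop}\label{MainProp}
For every $\kappa>0$ there is $\eta\in(0,\frac12)$ with the following property. Let $M$ be a complete oriented Einstein $4$-manifold with $|\lambda|\le3$, and let $0<r\le\eta^2$. If $x$ is $\eta$-split at scale $r$ and
$$\theta(x,r/\eta)-\theta(x,\eta r)\le\eta,$$
then $\theta(x,r)\le\kappa$.
\end{prop}

That is, an almost volume cone which almost contains a line is almost Euclidean. If $\eta$ may depend on an upper bound for $\theta(x,r)$, this is the codimension four theorem of \cite{CN}. What is new is that no such bound is needed.

\vspace{2mm}
\noindent{\bf Remark:} The Gibbons-Hawking spaces \cite{GH} have $\Gamma=\mathbb Z_k$ and $\chi=k$, so necessarily $A\ge1$. We do not compute $A$, and we do not know whether $A=1$ is admissible. In a complementary direction, Ozuch \cite{Oz2} has recently shown that finiteness of the energy of a Ricci-flat $4$-manifold is equivalent to finiteness of its second Betti number.
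\vspace{2mm}

To prove Proposition \ref{MainProp}, we slice a collapsed counterexample by a harmonic map to $\R^2$. The cone structure forces a definite amount of positive Euler characteristic on the slices, while collapse allows far fewer spheres among them. The slicing and the Bochner inequality for the Jacobian come from Cheeger-Naber \cite{CN}. Averaging the Gauss-Bonnet theorem over level sets of harmonic maps is an idea of Stern \cite{Stern}. The passage to Theorem \ref{Main1} uses a covering argument in the spirit of \cite{CN2}, and Chern's transgression form, which plays a similar role in Cheeger-Tian \cite{CT}.

Section 2 derives Theorems \ref{Main1} and \ref{Main2} from Proposition \ref{MainProp}. Section 3 states the convergence results we need, and Section 4 proves the proposition. Section 5 treats the four-sphere.

\section{Preliminaries and proofs of Theorems 1.2 and 1.3}

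Throughout, $M$ is complete, connected and Einstein with $|\lambda|\le3$, and $C,c$ denote positive universal constants. We may assume that $M$ is oriented. Indeed, a unit ball in the orientation cover has at least the volume and the energy of its image.

Define the {\it regularity radius} by
$$
\rr(x):=\sup\{r>0\ :\ |\Rm|\le r^{-2}\text{ and }{\rm inj}\ge r\text{ on }B(x,r)\}.
$$
It is $1$-Lipschitz, unless $M=\R^4$. By Anderson's $\varepsilon$-regularity theorem \cite{An2}, there is $\kappa_0>0$ such that
\begin{equation}\label{And}
\theta(x,r)\le\kappa_0,\ \ r\le1\quad\Longrightarrow\quad \rr(x)\ge cr.
\end{equation}
For $0<\rho\le\frac18$, put
$$
\mathcal A(x,\rho):=\{y:\rho\le d(x,y)\le2\rho\},\qquad D(x,\rho):=\theta(x,8\rho)-\theta(x,\rho).
$$
In this section we assume Proposition \ref{MainProp}.

\begin{lemm}\label{Decay}
There are universal constants $C_1\ge1$, $a>0$ and $\delta_0\in(0,1)$, with $a\log(1/\delta_0)\ge\delta_0$, such that the following holds. Suppose that $0<\delta\le\delta_0$, $D(x,\rho)\le\delta$ and $y\in\mathcal A(x,\rho)$. Then$:$\\
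$(1)$ Some minimizing geodesic of length $4\rho$ starting at $x$ passes within $C_1\delta^{1/4}\rho$ of $y$.\\
$(2)$ $\theta(y,\delta^{1/4}\rho)\le\max\{\kappa_0,\ \theta(x,8\rho)-a\log(1/\delta)\}$.
\end{lemm}

\begin{proof}
(1) Let $j(t,\xi)$ be the volume density in polar coordinates at $x$, divided by $\sinh^3t$ and extended by zero from the cut locus on. It is nonincreasing in $t$. Let $\bar j(t)$ be its mean over the unit sphere. Then $e^{-\theta(x,t)}$ is a weighted mean of $\bar j$ over $[0,t]$. Since $\bar j(4\rho)$ is at least the weighted mean over $[4\rho,8\rho]$, we have $\bar j(4\rho)\ge(1-C\delta)e^{-\theta(x,3\rho)}$.

The points of $B(x,3\rho)$ which lie on no geodesic as in (1) therefore have total volume at most
$$
V_{-1}(3\rho)\big(e^{-\theta(x,3\rho)}-\bar j(4\rho)\big)\le C\delta\,|B(x,3\rho)|.
$$
On the other hand, $|B(y,t\rho)|\ge ct^4|B(x,3\rho)|$ for $t\le1$. This proves (1).

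(2) Take $\eta$ from Proposition \ref{MainProp} with $\kappa=\kappa_0$. Let $m$ be the largest integer with $\eta^{2m+1}\ge C_1\delta^{1/4}$. By (1), $y$ is $\eta$-split at each scale $\eta^{2k}\rho$ with $1\le k\le m$.

If $\theta(y,\eta^{2k}\rho)\le\kappa_0$ for some such $k$, we are done by monotonicity. Otherwise, $\theta(y,\cdot)$ increases by at least $\eta$ on each interval $[\eta^{2k+1}\rho,\eta^{2k-1}\rho]$. Hence
$$
\theta(y,\delta^{1/4}\rho)\le\theta(y,\rho)-m\eta\le\theta(x,8\rho)+C-m\eta.
$$
As $m\ge c\log(1/\delta)-C$, assertion (2) follows for suitable $a$ and small $\delta_0$.
\end{proof}

The next lemma bounds the energy of a neck independently of its length.

\begin{lemm}\label{Neck}
There is a universal $\varepsilon\in(0,1)$ with the following property. Let $0<\delta\le\delta_0$, and let $\rho_j=2^j\rho_0\le\frac18$ for $0\le j\le m$. Suppose that $\theta(x,8\rho_m)\le a\log(1/\delta)$ and $D(x,\rho_j)\le\varepsilon\delta$ for all $j$. Then
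$$\E\Big(\bigcup_{j=0}^m\mathcal A(x,\rho_j)\Big)\le C/\delta.$$
\end{lemm}

\begin{proof}
Write $\mathcal A_j=\mathcal A(x,\rho_j)$. Lemma \ref{Decay}-(2) and \eqref{And} give $\rr\ge c\delta^{1/4}\rho_j$ on $\mathcal A_j$. Thus $\E(\mathcal A_j)\le C/\delta$ for each $j$, and we may assume $m\ge2$.

Put $\ell_j=\varepsilon^{1/8}\delta^{1/4}\rho_j$ and let $y\in\mathcal A_j$. By Lemma \ref{Decay}-(1), a minimizing geodesic of length $4\rho_j$ from $x$ passes within $C_1\varepsilon^{1/8}\ell_j$ of $y$. Extend its velocity at the point nearest to $y$ by radial parallel transport. This gives a unit vector field $Z_y$ on $B(y,\ell_j)$ with $|\nabla Z_y|\le C/\ell_j$.

We claim that, for small $\varepsilon$, the final velocity $\xi$ of any minimizing geodesic from $x$ to a point of $B(y,\ell_j)$ satisfies $\langle\xi,Z_y\rangle\ge\frac12$. If not, let $\varepsilon\to0$ along counterexamples, and rescale so that $\ell_j=1$. The manifolds, based at $y$, converge smoothly to $\R^4$. The chosen geodesics subconverge to a line, and the fields $Z_y$ to its direction $Z_\infty$. The functions $d(x,\cdot)-d(x,y)$ subconverge to a $1$-Lipschitz function with slope one along this line, which must be $\langle Z_\infty,\cdot\rangle$. Any limit of minimizing geodesics from $x$ is a half-line along which this function has slope one. So $\xi\to Z_\infty$, a contradiction.

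Fix such an $\varepsilon$. Combine the fields $Z_y$ by a partition of unity at the scales $\ell_j$. By the claim, the resulting field has length at least $\frac12$. Normalizing it, we get a unit field $Z$ near $\bigcup\mathcal A_j$ with $|\nabla Z|\le C/\ell_j$ on $\mathcal A_j$.

By Chern's transgression formula \cite{Chern}, the Euler form $\frac1{8\pi^2}|\Rm|^2d\mu$ equals $d\Pi$ there, where
$$|\Pi|\le C(|\Rm||\nabla Z|+|\nabla Z|^3)\le C\ell_j^{-3}\quad\text{on }\mathcal A_j.$$
Let $\zeta$ be a piecewise linear function of $d(x,\cdot)$ which rises from $0$ to $1$ on $\mathcal A_0$ and returns to $0$ on $\mathcal A_m$. Then
$$
\frac1{8\pi^2}\int\zeta|\Rm|^2\le C\int|\nabla\zeta||\Pi|\le C\sum_{j=0,m}\rho_j^3\ell_j^{-3}\le C\delta^{-3/4}.
$$
Adding $\E(\mathcal A_0)+\E(\mathcal A_m)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
For $L\ge0$, let $E(L)$ be the supremum of $\E(\Omega)$ over all $M$, all $r\le\frac1{16}$, and all compact sets $\Omega\subset M$ such that
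$$
{\rm diam}\,\Omega\le r,\qquad \theta(y,16r)\le L\ \text{ for all }y\in\Omega .
$$
(We put $E(L)=0$ if there is no such set.) The function $E$ is nondecreasing, and it is finite by Theorem \ref{ThmCN}. A unit ball $B(p,1)$ is covered by $C$ such sets with $L=\log(1/|B(p,1)|)+C$. So it suffices to find $A$ and $B$ with
\begin{equation}\label{Goal}
E(L)\le Be^{AL}\qquad\text{for all }L\ge0.
\end{equation}

Fix $L_0\ge\kappa_0+\delta_0$ with $e^{-L_0/a}\le\delta_0$, and require $B\ge E(L_0)$. Then \eqref{Goal} holds for $L\le L_0$. We proceed by induction in steps of $\delta_0$. Let $L>L_0$, assume \eqref{Goal} on $[0,L-\delta_0]$, and let $\Omega$ and $r$ be as above.

If $\theta(\cdot,16r)\le L-\delta_0$ on $\Omega$, then $\E(\Omega)\le E(L-\delta_0)\le Be^{AL}$. Otherwise, let $r_0>0$ be the least radius for which some $x\in\Omega$ has $\theta(x,r_0)=L-\delta_0$, and fix such an $x$. Then $\theta(\cdot,r_0)\le L-\delta_0$ on $\Omega$. Covering by sets of diameter $r_0/16$, we obtain
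\begin{equation}\label{Core}
\E(\Omega\cap B(x,r_0))\le C\,E(L-\delta_0)\le CBe^{AL}e^{-A\delta_0}.
\end{equation}

The rest of $\Omega$ lies in the annuli $\mathcal A_j=\mathcal A(x,\rho_j)$, where $\rho_j=2^jr_0\le r$ and $j\ge0$. The numbers $\delta_j=D(x,\rho_j)$ satisfy $\delta_j\le\delta_0$ and $\sum\delta_j\le3\delta_0$. Put $\delta_*=e^{-L/a}\le\delta_0$, and call $\mathcal A_j$ {\it quiet} if $\delta_j\le\varepsilon\delta_*$.

At most $C/\delta_*$ annuli are not quiet. So the quiet ones form at most $C/\delta_*$ runs of consecutive annuli. Lemma \ref{Neck} applies to each run with $\delta=\delta_*$, and gives
\begin{equation}\label{Quiet}
\sum_{\rm quiet}\E(\mathcal A_j)\le C\delta_*^{-2}=Ce^{2L/a}.
\end{equation}

If $\mathcal A_j$ is not quiet, put
$$\bar\delta_j=\max\{\delta_j,\delta_*\}\le\delta_j/\varepsilon,\qquad L_j=L-a\log(1/\bar\delta_j)\in[0,L-\delta_0].$$
Cover $\Omega\cap\mathcal A_j$ by at most $C/\bar\delta_j$ compact subsets of diameter at most $\bar\delta_j^{1/4}\rho_j/16$. By Lemma \ref{Decay}-(2), each of them has energy at most
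$$E(\max\{\kappa_0,L_j\})\le Be^{AL_j}=Be^{AL}\,\bar\delta_j^{\,aA}.$$
Here we used $E(\kappa_0)\le B$. If $aA\ge2$, it follows that
\begin{equation}\label{Loud}
\sum_{\rm not\ quiet}\E(\Omega\cap\mathcal A_j)\le CBe^{AL}\sum\bar\delta_j^{\,aA-1}\le CBe^{AL}\delta_0^{\,aA-2}.
\end{equation}

The constants $C$ in \eqref{Core}, \eqref{Quiet} and \eqref{Loud} do not depend on $A$, $B$ or $L$. Choose $A\ge2/a$ so large that the right sides of \eqref{Core} and \eqref{Loud} add up to at most $\frac12Be^{AL}$. Then choose $B$ so large that the same bound holds for \eqref{Quiet}. This closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
(1) Normalize $\lambda=3$. Then ${\rm diam}\,M\le\pi$, so $M$ is covered by $C$ unit balls, each of volume at least $c|M|$. Hence $\chi(M)\le C|M|^{-A}$, and $Y(M,[g])=12|M|^{1/2}$.

(3) This is Theorem \ref{Main1} after rescaling.

(2) We have $|B(p,r)|\ge\pi^2r^4/(2|\Gamma|)$ and $\chi(X)=\E(X)+1/|\Gamma|$ (see \cite{Nakajima}). Let $r\to\infty$ in (3).
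\end{proof}

\section{A review of two key results}

In this section, $(M_i,g_i,p_i)$ are complete Einstein $4$-manifolds with $\lambda_i\to0$, and $V_i=|B(p_i,1)|$.

\subsection{Noncollapsed limits:}
Theorem \ref{ThmCN}, combined with \cite{An1} and \cite{BKN}, gives the following.

\begin{thm}\label{Orb}
If $\inf V_i>0$, a subsequence converges in the pointed Gromov-Hausdorff sense to a complete Ricci-flat orbifold $X$. Its singular points are isolated, and their groups are nontrivial and act freely on $S^3$. The convergence is smooth on the regular part, and volumes of balls converge.
\end{thm}

\subsection{Almost cones and almost splittings:}
The following functions were constructed by Cheeger and Colding \cite[Sections 4 and 6]{CC}; see also \cite[Chapter 9]{Cheeger}. No lower bound for $V_i$ is required.

\begin{thm}\label{CCfun}
Fix $R>1$. The functions and integrals below are on $B(p_i,R)$, and $C$ may depend on $R$.\\
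$(1)$ Suppose that $|B(p_i,t)|/V_i\to t^4$ for every $t>0$. Then there are smooth functions $q_i$ such that $\Delta q_i=8$, $|\nabla q_i|\le C$, $q_i-d(p_i,\cdot)^2\to0$ uniformly, and
$$\int|\nabla^2q_i-2g_i|^2+\big||\nabla q_i|^2-4q_i\big|=o(V_i).$$
$(2)$ Suppose that $p_i$ lies within $o(1)$ of the midpoint of a minimizing geodesic whose length tends to infinity. Then there are harmonic functions $h_i$ such that $|\nabla h_i|\le C$ and
$$\int|\nabla^2h_i|^2+\big(|\nabla h_i|-1\big)^2=o(V_i).$$
\end{thm}

We also use standard consequences of a lower Ricci bound which are insensitive to collapse \cite{Cheeger}. These are the Poincar\'e and mean value inequalities, the Cheng-Yau gradient estimate, and cutoff functions with bounded gradient and Laplacian.

\section{Proof of Proposition 1.5}

For harmonic functions $h,w$ on an open subset of $M$, put
$$
u=(h,w),\qquad \omega=dh\wedge dw,\qquad J=|\omega|,\qquad \ho=\omega/J.
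$$
Expressions involving $\ho$ or $1/|\nabla h|$ are set equal to zero where they are undefined. Since $\Delta dh=\lambda\,dh$ and $\Delta dw=\lambda\,dw$ for the rough Laplacian,
\begin{equation}\label{Lap}
\Delta\omega=2\lambda\omega+2\sum_k\nabla_kdh\wedge\nabla_kdw .
\end{equation}
On $\{J>0\}$ we have $\Delta J=J|\nabla\ho|^2+\langle\Delta\omega,\ho\rangle$. Computing $\Delta(J^2+t^2)^{1/2}$ and letting $t\to0$ shows that, as distributions,
\begin{equation}\label{Kato}
\nu:=\Delta J+|\Delta\omega|\ \ge\ J|\nabla\ho|^2 .
\end{equation}
In particular, $\nu$ and $\Delta J$ are measures. The second fundamental form of a regular level set of $u$ satisfies $|\II|\le C|\nabla\ho|$.

Given $\gamma\in(0,\frac12)$, define
$$
B_x=B(x,\rr(x)/2),\qquad B_x^*=\{y\in B(x,\rr(x)/\gamma):\rr(y)>\gamma\,\rr(x)\}\supset B_x .
$$
Call $x$ {\it $\gamma$-good} if $u$ is defined on $B(x,\rr(x)/\gamma)$, if $|\lambda|\rr(x)^2\le\gamma$, and if
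\begin{align}
\int_{B_x^*}\frac{|\nabla^2h|^2}{|\nabla h|}&<\frac{\gamma}{\rr(x)^2}\int_{B_x}|\nabla h|,\label{Good1}\\
\int_{B_x^*}J|\nabla\ho|^2+|\Delta J|(B_x^*)&<\frac{\gamma}{\rr(x)^2}\int_{B_x}J.\label{Good2}
\end{align}
These conditions are invariant under rescaling $g$, $h$ and $w$ separately.

\begin{lemm}\label{Torus}
There is a universal $\gamma>0$ such that every closed component of a regular level set of $u$ which consists of $\gamma$-good points is a torus.
\end{lemm}

\begin{proof}
Consider a sequence of $\gamma_i$-good points $x_i\in M_i$ with $\gamma_i\to0$. Rescale so that $\rr(x_i)=1$. We first show that the level sets through $x_i$ subconverge, in the pointed smooth sense, to a flat cylinder or torus of injectivity radius $1$. We drop the index $i$ and pass to subsequences freely.

By Theorem \ref{Orb}, the manifolds converge to a Ricci-flat orbifold $X$. Each compact subset of its connected regular part eventually lies in $B_x^*$. Normalize $h$, and then $w$, so that $\int_{B_x}|\nabla h|=\int_{B_x}J=1$.

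The vector field $H=|\nabla h|^{-1/2}\nabla h$ satisfies $|\nabla H|^2\le|\nabla^2h|^2/|\nabla h|$ and $\int_{B_x}|H|^2=1$. By \eqref{Good1} and the Poincar\'e and Rellich theorems, it converges in $L^2_{\rm loc}$ to a nonzero parallel field on the regular part. Such a field cannot exist near a singular point, since the local group fixes no nonzero vector. So $X$ is smooth. Moreover, $\nabla h=|H|H$ converges in $L^1_{\rm loc}$. After subtracting constants, the harmonic functions $h$ therefore converge smoothly to a function with nonzero parallel gradient. Thus $X$ is the product of a line and a Ricci-flat $3$-manifold, and $X$ is flat.

On any small ball, $J$ is the sum of the nonnegative harmonic function with the same boundary values and a Green potential. The $L^1$-norm of this potential tends to zero by \eqref{Good2}. Harnack's inequality along chains of balls now shows that $J$ converges in $L^1_{\rm loc}$ to a positive harmonic function on $X$.

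Next we control $w$. Take a small box with smoothly converging coordinates $(h,y)$, where $y\in\R^3$. Since $|\partial_yw|\le CJ$, we can write $w=F(h)+f$, where $F$ is the mean of $w$ in $y$ and $f$ is bounded in $L^1$. As $h$ and $w$ are harmonic,
$$F''(h)|\nabla h|^2=-\Delta f.$$
Fix a bump function $\zeta(y)$ of integral one, and test this equation against
$$\xi(h)\zeta(y)\big/\big(|\nabla h|^2\sqrt{\det g}\,\big).$$
We find that $|\int F\xi''|\le C\|\xi\|_{C^2}\le C\|\xi''\|_\infty$ for all compactly supported $\xi$, with $C$ independent of $i$. By duality, $F$ lies at bounded $L^1$-distance from an affine function. The affine functions obtained on overlapping boxes differ by bounded amounts.

We may therefore subtract from $w$ a single affine function of $h$ so that $w$ is bounded in $L^1_{\rm loc}$. This changes neither $\omega$ nor the level sets of $u$. Being harmonic, $w$ then converges smoothly.

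The limit map $u:X\to\R^2$ is a submersion, because its Jacobian $J$ is positive. By \eqref{Good2}, its form $\ho$ is parallel. Hence $\ho=e\wedge e'$, where $e=\nabla h/|\nabla h|$ and $e'$ are parallel orthonormal fields. Let $S$ be the leaf of $\ker du$ through the base point. The flows of $e$ and $e'$ define a Riemannian covering $\R^2\times S\to X$. It is injective: $u$ is constant on leaves, $h$ increases along $e$ and is constant along $e'$, and $w$ increases along $e'$.

So $X=\R^2\times S$, and the level sets of $u$ are the copies of $S$. The surface $S$ is complete, flat and oriented. Its injectivity radius is $1$, because $\rr(x_i)=1$. This proves the convergence.

Now let $\Sigma$ be a component as in the statement, with $\gamma$ small. For each $x\in\Sigma$, the ball of radius $30$ about $x$ in $(\Sigma,\rr(x)^{-2}g)$ is as close as we wish, in $C^3$, to a ball in such a surface $S$. If one of these models has diameter at most $10$, then $\Sigma$ is a torus.

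Otherwise, at every $x\in\Sigma$ there is, up to reversal, exactly one geodesic loop of length less than $3\rr(x)$. This loop is nondegenerate and has length close to $2\rr(x)$, so it depends continuously on $x$. The initial unit vectors of the loop and of its reverse are almost opposite. Their difference spans a continuous line field on $\Sigma$. Since $\Sigma$ is oriented, it is a torus.
\end{proof}

We fix this $\gamma$ from now on.

\begin{proof}[Proof of Proposition \ref{MainProp}]
Suppose that the proposition fails for some $\kappa$ and a sequence $\eta_i\to0$. Rescale the counterexamples so that $r=1$, and call the base points $p_i$. Then $\lambda_i\to0$, both hypotheses of Theorem \ref{CCfun} hold, and $\limsup V_i<\pi^2/2$.

If $V_i\not\to0$, then some limit $X$ as in Theorem \ref{Orb} contains a line. It splits \cite{CC}, so it has no isolated singular point and is smooth. Since $|B(p,t)|/t^4$ is constant in $X$, it equals $\pi^2/2$, a contradiction. Hence $V_i\to0$. We drop the index $i$. By volume comparison,
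\begin{equation}\label{Small}
\sup_{B(p,5)}\rr\longrightarrow0 .
\end{equation}

{\it Step 1. The map.}
Take $q$ and $h$ from Theorem \ref{CCfun} with $R=20$. The gradient of $\langle\nabla q,\nabla h\rangle-2h$ is $(\nabla^2q-2g)\nabla h+\nabla^2h\,\nabla q$. By the Poincar\'e inequality, we can add a constant to $h$ so that
$$\int_{B(p,10)}(\langle\nabla q,\nabla h\rangle-2h)^2=o(V).$$
Then $|h|\le C$. Let $f\in H_0^1(B(p,10))$ solve $\Delta f=8(|\nabla h|^2-1)$. The Dirichlet Poincar\'e inequality holds on this ball, since there are points far outside it. Together with the Bochner formula and a cutoff, it gives
$$\int_{B(p,8)}f^2+|\nabla f|^2+|\nabla^2f|^2=o(V).$$

The function $w:=q-4h^2+f$ is harmonic. Hence $|\nabla w|\le C$ on $B(p,6)$, and so $f\to0$ uniformly on $B(p,5)$. We regard $u=(h,w)$ as a map on $B(p,5)$. Define functions on $\R^2$ by
$$P(s,t)=t+4s^2,\qquad Q(s,t)=t+3s^2,$$
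and put $\ee=|\nabla^2h|+|\nabla^2w-2g+8\,dh\otimes dh|$. The estimates above give
\begin{equation}\label{Model}
P(u)-d(p,\cdot)^2\to0\ \text{ uniformly},\qquad \int_{B(p,5)}\ee^2+|J^2-4Q(u)|=o(V).
\end{equation}
The model is $u=(s,|y|^2-3s^2)$ on $\R\times\R^3$, whose regular level sets are round spheres.

Since $Q(u)$ is uniformly Lipschitz, \eqref{Model} implies $Q(u)\ge-o(1)$. Testing $\Delta Q(u)=6|\nabla h|^2$ against a cutoff function shows that $Q(u)\ge4\beta^2$ at some point of $B(p,1)$, where $\beta\in(0,1)$ is universal.

Fix smooth functions $\phi,\psi:\R^2\to[0,1]$, compactly supported in $\{Q>\beta^2,\ P<9\}$, such that $\phi=1$ on $\{Q\ge3\beta^2,\ P\le2\}$ and $\psi=1$ near ${\rm supp}\,\phi$. We write $\phi,\psi$ also for their compositions with $u$. These are supported in $B(p,4)$, and they have bounded gradient and Laplacian because $u$ is harmonic and Lipschitz. Let $U=\{\psi=1\}\subset M$. It contains a neighborhood of fixed size of $u^{-1}({\rm supp}\,\phi)$. We have
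\begin{equation}\label{Deg}
\int\phi\ge cV,\qquad |\{\psi>0\}\cap\{J\le\beta\}|=o(V).
\end{equation}

{\it Step 2. The error measure.}
Define
$$\mm:=\nu+|\Delta\omega|+|\nabla^2h|^2/|\nabla h|.$$
We claim that, uniformly over Borel sets $G\subset U$,
\begin{equation}\label{Equi}
\mm(G)\le C|G|+o(V).
\end{equation}

By the Bochner formula and the refined Kato inequality $|\nabla|\nabla h||^2\le\frac34|\nabla^2h|^2$, we have
$$\Delta|\nabla h|\ge\frac{|\nabla^2h|^2}{4|\nabla h|}-|\lambda||\nabla h|$$
as distributions. Since $\int|\nabla h|\Delta\psi=\int(|\nabla h|-1)\Delta\psi=o(V)$, we obtain the first of the estimates
\begin{equation}\label{Err}
\int\psi\,\frac{|\nabla^2h|^2}{|\nabla h|}=o(V),\qquad \int\psi\,|\Delta\omega|=o(V).
\end{equation}
The second follows from \eqref{Lap} and \eqref{Model}.

Note that $|\nabla J|^2\le|\nabla\omega|^2\le C(1+\ee^2)$. On $\{J>\beta/2\}$, we therefore have $\nu\le C(1+\ee^2)+2|\Delta\omega|$. For the remaining region, choose a smooth nondecreasing function $\Phi$ with $\Phi'=1$ on $[0,\beta/2]$ and $\Phi=0$ on $[\beta,\infty)$. Then $\Delta\Phi(J)=\Phi'(J)\Delta J+\Phi''(J)|\nabla J|^2$, so
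$$
\int\psi\,\Phi'(J)\,d\nu=\int\psi\,\Phi'(J)|\Delta\omega|+\int\Phi(J)\Delta\psi-\int\psi\,\Phi''(J)|\nabla J|^2 .
$$
The right side is $o(V)$ by \eqref{Model}, \eqref{Deg} and \eqref{Err}. This proves \eqref{Equi}.

{\it Step 3. The slices have positive Euler characteristic on average.}
For almost every $z\in{\rm supp}\,\phi\subset\R^2$, the slice $\Sigma_z=u^{-1}(z)$ is a smooth closed oriented surface, possibly empty. Let $\Lambda=\ker du$, and let $K$ denote the sectional curvature of $M$. The Gauss equation, the Gauss-Bonnet theorem and the coarea formula give
\begin{equation}\label{GB}
2\pi\int_{\R^2}\phi(z)\chi(\Sigma_z)\,dz=\int\phi\,K(\Lambda)J+\int\phi\,(\det\II)\,J,
\end{equation}
where $\det\II=\langle\II_{11},\II_{22}\rangle-|\II_{12}|^2$.

Put $e=\nabla h/|\nabla h|$ and $v=\nabla w-\langle\nabla w,e\rangle e$, so that $J=|\nabla h||v|$. On an Einstein $4$-manifold, $K(\Lambda)=K(\Lambda^\perp)$, and here $\Lambda^\perp$ is spanned by $e$ and $v$. By the Ricci identity,
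$$
K(\Lambda)J=\pm(\nabla_a\nabla_b\nabla_ch-\nabla_b\nabla_a\nabla_ch)\,T^{abc},\qquad T=\frac{e\otimes v\otimes v}{|v|}.
$$
The map $v\mapsto v\otimes v/|v|$ is Lipschitz, also at $v=0$. Hence $T$ is bounded and locally Lipschitz on $\{\nabla h\ne0\}$, with
$$|\nabla T|\le C\big(|\nabla^2w|+|\nabla^2h|/|\nabla h|\big).$$

Insert the factor $\min\{1,|\nabla h|/t\}$, integrate by parts once, and let $t\to0$. The term containing the derivative of this factor is bounded by $C\int_{\{|\nabla h|<t\}}\phi\,|\nabla^2h|^2/|\nabla h|$, which tends to zero. Thus, by \eqref{Model} and \eqref{Err},
$$
\Big|\int\phi\,K(\Lambda)J\Big|\le C\int_U|\nabla^2h|\Big(1+|\nabla^2w|+\frac{|\nabla^2h|}{|\nabla h|}\Big)=o(V).
$$

On $\Lambda$ we have $\langle\II,\nabla h\rangle=O(\ee)$ and $\langle\II,\nabla w\rangle=-2g+O(\ee)$. So, on $\{J>\beta\}$,
$$
\II=-2g\otimes v/|v|^2+O(\ee),\qquad \det\II\ge c-C(\ee+\ee^2).
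$$
On $\{J\le\beta\}$ we use $|\det\II|\,J\le C\mm$, together with \eqref{Deg} and \eqref{Equi}. We conclude from \eqref{GB} that, for large $i$,
\begin{equation}\label{Lower}
\int_{\R^2}\phi(z)\chi(\Sigma_z)\,dz\ge cV .
\end{equation}

{\it Step 4. Few slices contain spheres.}
We have $J\le C|\nabla h|$ and $J|\nabla\ho|^2+|\Delta J|\le2\mm$. By \eqref{Small}, \eqref{Good1} and \eqref{Good2}, for large $i$ every point $x\in u^{-1}({\rm supp}\,\phi)$ which is not $\gamma$-good satisfies $B_x^*\subset U$ and
\begin{equation}\label{Bad}
\rr(x)^{-2}\int_{B_x}J\le C\,\mm(B_x^*).
\end{equation}

Among these points, choose a maximal family $\{x_k\}$ for which the balls $B(x_k,\rr_k/50)$ are disjoint, where $\rr_k=\rr(x_k)$. Write $B_k=B_{x_k}$ and $B_k^*=B^*_{x_k}$. As $\rr$ is $1$-Lipschitz, each of the points in question lies in some $B(x_k,\rr_k/10)$.

If $y\in B_k^*$, then $\rr_k$ is comparable to $\rr(y)$ and $d(y,x_k)\le C\rr(y)$. Hence the sets $B_k^*$ have bounded overlap. Also, $|B_k^*|\le C\rr_k^4\le C|B_k|$.

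We claim that $\sum_k|B_k|=o(V)$. If $\int_{B_k}J\le\frac\beta2|B_k|$, then at least half of $B_k$ lies in $\{J\le\beta\}$. Such balls have total volume $o(V)$ by \eqref{Deg}. Each other ball satisfies $|B_k|\le C\rr_k^2\,\mm(B_k^*)$ by \eqref{Bad}. These have total volume $o(V)$ by \eqref{Small}, since $\mm(U)\le CV$. This proves the claim. Now \eqref{Equi} gives
\begin{equation}\label{Sum}
\sum_k\mm(B_k^*)\le C\,\mm\Big(\bigcup_kB_k^*\Big)=o(V).
\end{equation}

Let $N(z)$ be the number of spheres among the components of a regular slice $\Sigma_z$, so that $\chi(\Sigma_z)\le2N(z)$. By Lemma \ref{Torus}, each such sphere $\Sigma$ meets some $B(x_k,\rr_k/10)$. The ball $B_k$ has bounded geometry at scale $\rr_k$. So the monotonicity inequality for surfaces \cite[Section 1]{Simon} gives
$$\int_{\Sigma\cap B_k}(\rr_k^{-2}+|\II|^2)\ge c.$$
Sum over the spheres and integrate in $z$. By the coarea formula, \eqref{Bad} and \eqref{Sum},
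$$
\int_{\R^2}\phi(z)N(z)\,dz\le C\sum_k\int_{B_k}(\rr_k^{-2}+|\nabla\ho|^2)J\le C\sum_k\mm(B_k^*)=o(V).
$$
This contradicts \eqref{Lower}.
\end{proof}

\section{Proof of Theorem 1.4}

We use two more results. The first is due to Cheeger and Tian \cite{CT}: there is a universal $\varepsilon_1>0$ such that $\E(B(x,r))\le\varepsilon_1$ and $r\le1$ imply $|\Rm|\le Cr^{-2}$ on $B(x,r/2)$, with no volume assumption. The second is due to Crisp and Hillman \cite{CH}: if a spherical space form $S^3/\Gamma$ embeds smoothly in $S^4$, then $\Gamma$ is trivial or is the quaternion group $Q_8$. The idea of combining the latter with the eta invariant is taken from \cite{AES}.

\begin{lemm}\label{Sphere}
There is a universal $\eta\in(0,1)$ such that, for every Einstein metric on $S^4$ with $|\lambda|\le3$,
$$
\rho\le\eta,\ \ \theta(x,\eta\rho)\ge\kappa_0\quad\Longrightarrow\quad\theta(x,\rho)-\theta(x,\eta\rho)\ge\eta .
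$$
\end{lemm}

\begin{proof}
Take counterexamples with $\eta\to0$. Since $\E(S^4)=2$, we can choose $\sigma$ and $R\to\infty$ such that $[\sigma/R,R\sigma]\subset[\eta\rho,\rho]$ and the energy of $\{\sigma/R\le d(x,\cdot)\le R\sigma\}$ tends to zero. Rescale so that $\sigma=1$. Then $\lambda\to0$ and $\limsup|B(x,1)|<\pi^2/2$. Theorem \ref{CCfun}-(1) provides a function $q$ on $B(x,5)$.

For each $t>0$, the curvature is uniformly bounded on $\{t\le d(x,\cdot)\le4\}$, by \cite{CT}. The tensor $T=\nabla^2q-2g$ satisfies $\Delta T=\Rm*T$. The mean value inequality, followed by interior estimates on local covers, shows that $T\to0$ with all derivatives on smaller annuli. Also, $|\nabla q|^2-4q\to0$ uniformly there.

By the Ricci identity, $\Rm(\cdot,\cdot)\nabla q\to0$. On an Einstein $4$-manifold, $R_{iabc}R_j{}^{abc}=|\Rm|^2g_{ij}$. Hence $\Rm\to0$ on these annuli.

Let $N$ be a component of $\{q=1\}$. Its principal curvatures and its sectional curvatures tend to $1$. By \cite{Hamilton}, $N$ is diffeomorphic to some $S^3/\Gamma$, and by \cite{CH}, $\Gamma$ is trivial or $Q_8$. Klingenberg's injectivity radius estimate, applied to the universal cover, shows that $N$ does not collapse. So it subconverges smoothly to the round $S^3/\Gamma$.

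Suppose that $\Gamma$ is trivial. For $t\in(0,1]$, the gradient lines of $q$ carry $N$ to a hypersurface in $\{q=t^2\}$ of area $2\pi^2t^3+o(1)$. Hence $\liminf|B(x,1)|\ge\pi^2/2$, a contradiction.

Suppose that $\Gamma=Q_8$. Let $\Omega\subset S^4$ be the domain bounded by $N$ for which $\nabla q$ points outward. By the Mayer-Vietoris sequence, $\Omega$ is a rational homology ball, so it has Euler characteristic $1$ and signature $0$. The eta invariant of the round $S^3/Q_8$ is $\pm\frac34$ (see \cite{Hitchin}). The Gauss-Bonnet and signature formulas with boundary \cite{APS} give
$$
\E(\Omega)\to1-\frac18,\qquad \frac1{12\pi^2}\Big|\int_\Omega|W^+|^2-|W^-|^2\Big|\to\frac34 .
$$
The second limit implies $\liminf\E(\Omega)\ge\frac98$, which contradicts the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Apply Lemma \ref{Sphere} with $\rho=\eta,\eta^2,\dots$. Since $\theta\ge0$, there is an integer $k\le3+\theta(x,1)/\eta$ with $\theta(x,\eta^k)\le\kappa_0$. By \eqref{And},
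$$|\Rm|(x)\le C\eta^{-2k}\le C\,|B(x,1)|^{-A'},\qquad A'=2\eta^{-1}\log(1/\eta).$$
If $\lambda=3$, then $|B(x,1)|\ge c\,{\rm Vol}(S^4,g)=c\,Y(S^4,[g])^2/144$, which gives the last assertion.
\end{proof}

\end{document}
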